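# A Hasse principle for Fourier coefficients on Sp(4), and non-vanishing of ring class twists of spinor L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a tempered cuspidal representation of Sp(4) over a number field has a non-zero Fourier coefficient at a prescribed non-degenerate binary form if and only if it has one everywhere locally. Consequently every imaginary quadratic field occurs in the Fourier expansion of every level one Siegel cusp form of degree two outside the Maass space. We also obtain, for a prescribed imaginary quadratic field, infinitely many non-zero central values of spinor L-functions in ring class towers. This applies to modular abelian surfaces and to symmetric cubes of elliptic curves.

## 1. Introduction

Let $\mathcal F=\sum a(\mathcal F,T)e^{2\pi i\operatorname{tr}TZ}$ be a Siegel cusp form of degree two. Say that a field $K$ *occurs* in $\mathcal F$ if $a(\mathcal F,T)\ne0$ for some $T$ with $K=\mathbb Q(\sqrt{-\det T})$. For an eigenform this means that some Bessel period for $K$ is non-zero. Which fields occur?

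### Previous results

Every cusp form on a symplectic group has some non-zero non-degenerate coefficient (Li [Li]). Infinitely many fields occur, by Saha [Sa] in level one, by Saha–Schmidt [SS] for newforms of square-free level, and by Marzec [Ma] for paramodular newforms of odd square-free level. Jääsaari–Lester–Saha [JLS] obtain $X^{1-\epsilon}$ fields of discriminant up to $X$; see also [DS]. These results do not allow one to prescribe the field.

For central values, non-vanishing in ring class towers of a fixed field is known for $\mathrm{GL}_2$ (Cornut–Vatsal [CV]) and for certain Yoshida lifts [HN]. Hsieh–Yamana [HY] constructed anticyclotomic $p$-adic spinor L-functions. Radziwiłł–Yang [RY] proved non-vanishing of Dirichlet twists on $\mathrm{GL}_4$ over $\mathbb Q$.

The closest result is due to Jiang–Zhang [JZ]. For a generic parameter of $\mathrm U(n)$, $n\le4$, they find one character of $\mathrm U(1)$ with non-zero twisted central value. They explicitly leave aside ramification conditions on the character and the number of such characters.

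### New results

Let $F$ be a number field, $\mathbb A$ its adeles, and $\psi$ a non-trivial character of $F\backslash\mathbb A$. Write $[G]=G(F)\backslash G(\mathbb A)$, and likewise for other groups. Let $G=\mathrm{Sp}_4$, with Siegel unipotent radical $N=\{n(B):B\in\mathrm{Sym}_2\}$. Put
$$\psi_T(n(B))=\psi(\operatorname{tr}TB),\qquad \ell_T(\varphi)=\int_{[N]}\varphi(n)\psi_T(n)^{-1}dn .$$
A *$T$-functional* on a local representation is a non-zero continuous $(N,\psi_T)$-equivariant functional on its smooth vectors. "Tempered" means tempered at every place.

**Theorem A.** Let $\pi$ be an irreducible tempered representation of $\mathrm{Sp}_4(\mathbb A)$, realized in the cusp forms, and let $T\in\mathrm{Sym}_2(F)$ be non-degenerate. Then $\ell_T$ is non-zero on $\pi$ if and only if every $\pi_v$ has a $T$-functional.

**Theorem B.** If $\mathcal F\in S_k(\mathrm{Sp}_4(\mathbb Z))$ is not in the Maass space, then every imaginary quadratic field occurs in $\mathcal F$.

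For example, forms orthogonal to the Maass space are determined by their coefficients with $\det T$ a perfect square.

Write $\eta_K$ for the quadratic character of $K$.

**Theorem C.** Let $\Pi$ be a tempered cuspidal representation of $\mathrm{PGSp}_4(\mathbb A_{\mathbb Q})$ which contains a holomorphic Siegel form of scalar weight $k\ge2$ and has generic finite components. Let $K$ be any imaginary quadratic field with $\Pi\not\cong\Pi\otimes\eta_K$. There is an integer $M$ such that, for every prime $p\nmid M$, infinitely many ring class characters $\chi$ of $K$ of conductor dividing $Mp^\infty$ satisfy
$$L(\tfrac12,\Pi\times\mathrm{AI}(\chi))\ne0 .$$

This L-function has degree 8 over $\mathbb Q$. There is no ordinarity hypothesis and no restriction on the conductor of $\Pi$. Level one eigenforms outside the Maass space satisfy the hypotheses for every $K$. We do not bound $M$, and we obtain infinitely many $\chi$ rather than almost all.

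Call an abelian surface $A/\mathbb Q$ *modular* if $H^1(A)$ corresponds, compatibly at all places, to a cuspidal representation of $\mathrm{GL}_4$ of symplectic type. See [BCGP] for modularity theorems.

**Corollary D.** Let $K$ be any imaginary quadratic field.

1. If $A/\mathbb Q$ is a modular abelian surface with $\mathrm{End}(A_{\overline{\mathbb Q}})=\mathbb Z$, then $L(A/K,\chi,1)\neq0$ for infinitely many ring class characters $\chi$.
2. If $E/\mathbb Q$ is an elliptic curve without CM, then $L(\mathrm{Sym}^3E/K,\chi,2)\ne0$ for infinitely many ring class characters $\chi$.

In both cases the conductors can be restricted as in Theorem C.

### Method

Marzec [Ma], following Saha's strategy, uses Hecke operators and a minimal discriminant argument to find a primitive coefficient. She moves it into a Fourier–Jacobi coefficient of good index, and then applies the theory of modular forms in one variable.

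We apply these steps to the theta lift of $\pi$ to the orthogonal group of $T$ plus two hyperbolic planes. This lift is also used in [FM], and the group is closely related to the group $\mathrm U(2,2)$ of [JZ]. Its Fourier–Jacobi coefficients have integral weight rather than half-integral weight. Multiplicity one for $\mathrm{SL}_2$ then lets us pass from a coefficient that is locally correct at finitely many places to exactly the prescribed one.

## 2. Notation and quoted results

Necessity in Theorem A follows by restricting $\ell_T$ to one tensor factor. Until the end of §6 we assume the local conditions. Replacing $T$ by a rationally equivalent form changes nothing, so take $T=\mathrm{diag}(t_0,t_1)$.

### The orthogonal group

Let $Y=Fx_0\oplus Fy_0$, with $q(ax_0+by_0)=t_0a^2+t_1b^2$. Put
$$V_4=Fe_2\oplus Y\oplus Ff_2,\qquad V=Fe_1\oplus V_4\oplus Ff_1,\qquad H=\mathrm O(V).$$
Here $(x,y)=q(x+y)-q(x)-q(y)$, and $e_i,f_i$ are hyperbolic pairs. Set
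$$Q(x,y)=\begin{pmatrix}q(x)&(x,y)/2\\(x,y)/2&q(y)\end{pmatrix}.$$
For $e$ isotropic and $y\perp e$, the Eichler transformation is
$$\mathsf E(e,y)z=z+(z,e)y-(z,y)e-q(y)(z,e)e .$$
Write $u(y)=\mathsf E(e_1,y)$ for $y\in V_4$. Let $M_1$ be the group of elements $m(\lambda,r)\in H$ which act by $\lambda$ on $e_1$, by $\lambda^{-1}$ on $f_1$, and by $r\in\mathrm O(V_4)$ on $V_4$. Put $x\cdot m(\lambda,r)=\lambda r^{-1}x$.

For a smooth function $\Theta$ on $[H]$ and $x\in V_4(F)$, define
$$\Theta_x(h)=\int_{[V_4]}\Theta(u(y)h)\psi(-(x,y))\,dy .$$
Then $\Theta_x(\gamma h)=\Theta_{x\cdot\gamma}(h)$ for $\gamma\in M_1(F)$.

### The Weil representation

The following standard formulas hold locally and adelically; see [MVW, Ra]. Write $G=\mathrm{Sp}(W)$, with symplectic basis $\varepsilon_1,\varepsilon_2,\varepsilon_1^*,\varepsilon_2^*$. The stabilizer $J$ of $\varepsilon_1$ is generated by $N$, the Levi elements $e(a):\varepsilon_2\mapsto\varepsilon_2+a\varepsilon_1$, and $G'=\mathrm{Sp}(F\varepsilon_2+F\varepsilon_2^*)$. Put $N^+=N\{e(a)\}$.

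The Weil representation $\omega$ of $G\times H$ acts on $\mathcal S(W\times V_4^2)$. We have $(\omega(g)\Phi)(w)=\omega_4(g)\Phi(g^{-1}w)$, where $\omega_4$ is the Schrödinger model for $V_4$. The element $u(y)$ acts trivially at $w=0$, and multiplies $\Phi(\varepsilon_1;x,\cdot)$ by $\psi((x,y))$.

For each $x$, the group $J$ acts on the functions $\xi=\Phi(\varepsilon_1;x,\cdot)\in\mathcal S(V_4)$ by a representation $\rho_x$. It is given by
$$\rho_x(n(B))\xi(y)=\psi(\operatorname{tr}BQ(x,y))\xi(y),\qquad \rho_x(e(a))\xi(y)=\xi(y+ax),\tag{1}$$
and by the Weil representation on $G'$. Put
$$\xi^\sharp(a^*,c;y)=\int\xi(ae_2+y+cf_2)\psi(aa^*)\,da\qquad(y\in Y).\tag{2}$$
In these coordinates $G'$ acts linearly on the plane $(a^*,c)$, and by the Weil representation for $Y$ on the last variable. The point $w_0=(1,0)$ has stabilizer $N\cap G'$. If $x\in Y$, then $N^+$ acts on $\xi^\sharp(w_0;\cdot)\in\mathcal S(Y)$ by the formulas (1).

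Let $\theta(\pi)$ be the span of the lifts $\int_{[G]}\theta_\Phi(g,h)\overline{\varphi(g)}\,dg$, with $\Phi$ Schwartz and $\varphi\in\pi$ smooth. Put $\mathcal U_v=\omega_v\otimes\overline{\pi_v}$, completed at archimedean places.

### Quoted results

**(Q1)** The Hausdorff $G(F_v)$-coinvariants of $\mathcal U_v$ have finite length under $H(F_v)$. If non-zero, they have a unique irreducible quotient. This is Howe duality [Ho, MVW, GT].

**(Q2)** For tempered $\pi_v$, the integral
$$Z_v(\mathbf u,\mathbf u')=\int_{G(F_v)}\langle g\mathbf u,\mathbf u'\rangle\,dg$$
is an absolutely convergent, continuous, positive semidefinite form on $\mathcal U_v$; compare [HLS, Appendix]. Indeed, in Cartan coordinates $|a_1|\ge|a_2|\ge1$, the integrand times the Jacobian is $O(|a_1|^{-1+\epsilon}|a_2|^{-2})$. Positivity holds with $C_c^\infty(G(F_v))$ in place of $\pi_v$, since $\omega_v\otimes L^2(G(F_v))$ is a multiple of the regular representation. It passes to tempered representations by dominated convergence.

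**(Q3)** If $\pi$ has a non-zero lift to a smaller space in the Witt tower of $V$, then $\theta(\pi)\neq0$ [Ra]. Suppose instead that those lifts vanish and that all local lifts to $V$ are non-zero. Let $\eta$ be the discriminant character of $V$. Then the standard L-function $L(s,\pi\otimes\eta)$ is holomorphic at $s=1$, and $\theta(\pi)\ne0$ if its value there is non-zero. This is the Rallis inner product formula and the local–global criterion of [GQT, §1], in their case $m=d(n)+1$.

**(Q4)** The representation $\pi$ has a weak functorial lift to $\mathrm{GL}_5$ [CFK]. L-functions of unitary cuspidal representations of $\mathrm{GL}_n$ have no zero on $\operatorname{Re}s=1$ [JS].

**(Q5)** Every cuspidal representation of $\mathrm{SL}_2(\mathbb A)$ occurs in the restriction of one of $\mathrm{GL}_2(\mathbb A)$ [LL], and has multiplicity one in the cusp forms [R].

## 3. A theta lift with prescribed local Fourier support

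Let $\Omega_v=\{x\in V_4(F_v):q(x)\in t_0F_v^{\times2}\}$. This set is open and $M_1(F_v)$-stable. For $\beta\in\mathcal S(V_4(F_v))$ put
$$\omega(\beta)=\int\beta(y)\omega(u(y))\,dy,\qquad\hat\beta(x)=\int\beta(y)\psi((x,y))\,dy .$$

**Lemma 1.** For every $v$ there are a vector $\Phi\otimes\bar\varphi\in\mathcal U_v$ outside the radical of $Z_v$, and a function $\beta$ with $\hat\beta\in C_c^\infty(\Omega_v)$, such that $\omega(\beta)\Phi=\Phi$.

*Proof.* We work over $F_v$. The map $(c,r)\mapsto c\,rx_0$ from $F_v^\times\times\mathrm{SO}(V_4)$ to $V_4$ is a submersion. So on a neighbourhood $\Omega'\subset\Omega_v$ of $x_0$ we can write $x=c(x)r(x)x_0$, with $c,r$ analytic and $c(x_0)=1$. Put
$$D=\Omega'\times(Y\smallsetminus F_vx_0),\qquad Q_D(x,y)=Q(c(x)x_0,y).$$
The map $Q_D:D\to\mathrm{Sym}_2$ is a submersion, and $Q_D(x_0,y_0)=T$. Define a unitary representation $\tau$ of $N^+$ on $L^2(D)$ by
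$$\tau(n(B))\xi=\psi(\operatorname{tr}BQ_D)\xi,\qquad\tau(e(a))\xi(x,y)=\xi(x,y+ac(x)x_0).$$

The unitarily induced representation $\mathrm{Ind}_{N^+}^G\tau$ embeds isometrically in the $L^2$-completion of $\omega$, by three identifications.

- Since $J\backslash G=W\smallsetminus0$, that completion is induced from the representation $\int^\oplus\rho_x\,dx$ of $J$.
- For $x\in\Omega'$, the isometry $r(x)$ identifies $\rho_x$ with $\rho_{c(x)x_0}$.
- Since $N^+\backslash J=F_v^2\smallsetminus0$, the transform (2) identifies $\rho_{c(x)x_0}$ with the representation induced from the action (1) of $N^+$ on $L^2(Y)$.

For real $\alpha\in C_c^\infty(G)$ and $\xi\in C_c^\infty(D)$, let $\Phi_{\alpha,\xi}$ correspond to the section
$$g\mapsto\int_{N^+}\alpha(ng)\tau(n)^{-1}\xi\,dn .$$
This is a Schwartz vector. Indeed, at the two stages of induction it is a smooth compactly supported function on $F_v^2\smallsetminus0$, respectively $W\smallsetminus0$, with values in a Schwartz space. Its support in $x$ lies in a compact subset of $\Omega'$. Hence it is fixed by $\omega(\beta)$ whenever $\hat\beta=1$ on that subset. It remains to show that $Z_v$ is non-zero on these vectors.

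Put $\mu(n)=\langle\tau(n)\xi,\xi'\rangle$. Then
$$\mu(n(B)e(a))=\int_D\psi(\operatorname{tr}BQ_D)\,\kappa(x,y,a)\,dx\,dy,\qquad \kappa=\xi(x,y+ac(x)x_0)\overline{\xi'(x,y)} .$$
For any $\kappa\in C_c^\infty(D\times F_v)$ this integral is compactly supported in $a$. It is Schwartz in $B$, because $Q_D$ is a submersion. The resulting map $\kappa\mapsto\mu\in L^1(N^+)$ is continuous. Unfolding the inner product of sections gives
$$Z_v(\Phi_{\alpha,\xi}\otimes\bar\varphi,\Phi_{\alpha',\xi'}\otimes\bar\varphi')=\int_{N^+}\mu(n)\overline{\langle\pi_v(n)\pi_v(\alpha)\varphi,\pi_v(\alpha')\varphi'\rangle}\,dn .$$

Suppose that all these numbers vanish. Then $\pi_v(\bar\mu)=0$ for all $\xi,\xi'$. The functions $\kappa$ that arise are the restrictions of $\xi\otimes\bar\xi'$ to a closed submanifold $D\times F_v$ of $D\times D$, so they span a dense subspace. Hence $\pi_v(\bar\mu)=0$ for every $\kappa$.

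Take $\kappa=\kappa_1(x,y)\kappa_2(a)$ with $\kappa_1\ge0$ and $\kappa_1(x_0,y_0)>0$, and let $\kappa_2$ tend to the delta function. We get $\pi_v(\bar\mu_1)=0$, where $\mu_1\in\mathcal S(N)$ is the Fourier transform of the push-forward density $(Q_D)_*\kappa_1$. But composing a $T$-functional with $\pi_v(\bar\mu_1)$ multiplies it by a positive constant times $((Q_D)_*\kappa_1)(T)>0$. This is a contradiction. ∎

Let $\mathcal O_v$ be the integers of $F_v$. Let $L_v\subset V_4(F_v)$ and $\Lambda_v\subset V(F_v)$ be the $\mathcal O_v$-spans of our bases. Put $\mathbf K_v=\mathrm O(\Lambda_v)$ and $\mathbf K^S=\prod_{v\notin S}\mathbf K_v$.

Call a finite set $S$ of places *admissible* if it satisfies three conditions:

- it contains the archimedean and dyadic places;
- the ring of $S$-integers is principal;
- outside $S$, the numbers $t_0,t_1$ are units and $\psi_v$ has conductor $\mathcal O_v$.

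Write $t\sim_St_0$ if $t\in t_0F_v^{\times2}$ for every $v\in S$.

**Lemma 2.** There are an admissible $S$, a $\mathbf K^S$-invariant $\Theta\in\theta(\pi)$, and $x\in V_4(F)$, such that $q(x)\sim_St_0$ and $\Theta_x\not\equiv0$.

*Proof.* By Lemma 1 all local lifts are non-zero. The lift in (Q4) is a constituent of a representation induced from cuspidal representations. These are unitary, because almost all Satake parameters have absolute value one. So the partial L-function of $\pi\otimes\eta$ has no zero at $s=1$. Local factors have no zeros, so (Q3) gives $\theta(\pi)\ne0$.

Choose a pure tensor $\otimes\mathbf u_v$ with non-zero lift. Choose an admissible $S$ outside which the $\mathbf u_v$ are the standard spherical vectors.

Fix $v\in S$. The quotient $\mathcal U_v/\mathrm{rad}\,Z_v$ is non-zero, unitarizable and of finite length. By (Q1) it is therefore irreducible, and it is the unique irreducible quotient of the coinvariants. With the other components fixed, the global lift is a non-zero continuous map on $\mathcal U_v$ which is $G(F_v)$-invariant and $H(F_v)$-equivariant. Its kernel thus lies in $\mathrm{rad}\,Z_v$. We may therefore replace $\mathbf u_v$ by the vector of Lemma 1 and keep a non-zero lift. Do this successively for all $v\in S$, and call the resulting lift $\Theta$.

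Put $F_S=\prod_{v\in S}F_v$. By weak approximation for $\mathrm{SO}(V)$, the set $H(F)M_1(F_S)$ is dense in $H(F_S)$. So $\Theta(h)\ne0$ for some $h$ with $h_S\in M_1(F_S)$, and then $\Theta_x(h)\neq0$ for some $x$. For $v\in S$ we have $\Theta_x(h)=\hat\beta_v(x\cdot h_v)\Theta_x(h)$. Hence $x\in\Omega_v$. ∎

## 4. A primitive coefficient of index one

Fix $S$ and $x$ as in Lemma 2. Let $\mathcal M$ be the space of $\mathbf K^S$-invariant functions in $\theta(\pi)$. The next lemma adapts the minimal discriminant argument of [Ma].

**Lemma 3.** There are $\Theta\in\mathcal M$ and $h\in H(\mathbb A)$ with $\Theta_x(h)\ne0$ such that, for all $v\notin S$, we have $h_v\in M_1(F_v)$ and $x\cdot h_v$ is primitive in $L_v$.

*Proof.* By the Iwasawa decomposition we can start with $h_v\in M_1(F_v)$ for all $v\notin S$. Primitivity then fails at only finitely many $v$. We treat them one at a time, keeping the other components $h^v$ fixed. Let $\varpi$ be a uniformizer at $v$.

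If $m=m(\lambda,r)$ and $\Theta_x(mh^v)\neq0$, invariance under $u(L_v)$ gives $x\cdot m\in L_v$. Thus $\lambda^2q(x)$ is integral. We can therefore choose a pair $(\Theta,m)$, with $\Theta\in\mathcal M$ and $\Theta_x(mh^v)\ne0$, for which $\mathrm{ord}\,\lambda$ is minimal.

Suppose that $x\cdot m\in\varpi L_v$. Put $a=m(\varpi,1)$. The cosets $ka\mathbf K_v$ in $\mathbf K_va\mathbf K_v$ correspond to the Kneser neighbours $ka\Lambda_v$, that is, to the isotropic lines spanned by $kf_1$ in $\Lambda_v/\varpi\Lambda_v$.

If a coset has Iwasawa representative $u(y)m(\lambda',r')$, its lattice meets $F_ve_1$ in $\lambda'\mathcal O_ve_1$. Hence $\mathrm{ord}\,\lambda'\le1$, with equality exactly when $(e_1,kf_1)$ is a unit. The cosets with equality are $u(y)a\mathbf K_v$ for $y\in L_v/\varpi L_v$.

Let $\Theta'\in\mathcal M$ be the image of $\Theta$ under the Hecke operator of this double coset. By minimality, only the cosets with equality contribute to $\Theta'_x(ma^{-1}h^v)$. Since $x\cdot ma^{-1}\in L_v$, we get
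$$\Theta'_x(ma^{-1}h^v)=\#(L_v/\varpi L_v)\,\Theta_x(mh^v)\ne0 .$$
This contradicts minimality. ∎

For $t\in F^\times$ put $z_t=f_2+te_2$, so that $q(z_t)=t$.

**Lemma 4.** There are $\Theta\in\mathcal M$ and $t\sim_St_0$ with $\Theta_{z_t}(1)\ne0$.

*Proof.* Take $\Theta,h$ from Lemma 3, with $h_v=m(\lambda_v,r_v)$ for $v\notin S$. Choose $\lambda\in F^\times$ such that all $\lambda_v/\lambda$ are units, and put $t=\lambda^2q(x)$. By Witt's theorem some $\gamma=m(\lambda,r)\in M_1(F)$ satisfies $x\cdot\gamma=z_t$. Replace $(x,h)$ by $(z_t,\gamma^{-1}h)$ and absorb the units into $\mathbf K^S$. Now $h_v=r_v\in\mathrm O(V_4)(F_v)$, and $r_v^{-1}z_t$ is primitive in $L_v$.

In particular $t\in\mathcal O_v$, so $z_t$ is primitive too. By Witt's theorem for unimodular lattices, $\mathrm O(L_v)$ is transitive on primitive vectors of a given norm. So we may assume that $r_v$ fixes $z_t$. Using the reflection in $x_0$, we may also assume that $r_v\in R(F_v)$, where $R=\mathrm{SO}(z_t^\perp)$ and the complement is taken in $V_4$.

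We claim that
$$R(\mathbb A^S)=R(F)\,(R(\mathbb A^S)\cap\mathbf K^S).$$
The space $z_t^\perp=\langle-t\rangle\oplus Y$ is isotropic at every $v\in S$, because $t\sim_St_0$. Thus $R=\mathcal D^\times/F^\times$ for a quaternion algebra $\mathcal D$ split at $S$. By the norm theorem, every element of $F^\times$ is a spinor norm from $R(F)$. For $v\notin S$, every unit is a spinor norm from $\mathrm{SO}(Y)(\mathcal O_v)$. Since the $S$-integers are principal, the claim reduces to elements of trivial spinor norm. For these it is strong approximation for the norm one group of $\mathcal D$.

As $\Theta_{z_t}$ is left $R(F)$-invariant, it is non-zero at some element of $H(F_S)$. Translate $\Theta$ on the right by that element. ∎

## 5. Passing from $t$ to $t_0$

For a function $f$ on $[\mathrm{SL}_2]$ put
$$W_tf(s)=\int_{F\backslash\mathbb A}f\left(\begin{pmatrix}1&b\\0&1\end{pmatrix}s\right)\psi(-tb)\,db .$$

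**Lemma 5.** Let $f\in L^2([\mathrm{SL}_2])$ be invariant under $\mathrm{SL}_2(\mathcal O_v)$ for all $v\notin S$. If $t\sim_St_0$ and $W_tf\ne0$, then $W_{t_0}f\ne0$.

*Proof.* The maps $W_t$ are continuous from $L^2$ to $L^2_{\rm loc}$. So $\mathcal N=\ker W_{t_0}$ is a closed invariant subspace. The space $L^2$ is the sum of the constants, the continuous spectrum, and the cuspidal representations $\sigma$. By (Q5) these summands are pairwise disjoint representations. Hence the projection onto each of them preserves $\mathcal N$.

We first show that $\mathcal N$ meets the continuous spectrum trivially. That spectrum is the direct integral of the principal series $I(\chi)$, over unitary idele class characters modulo inversion. Outside a countable set these are irreducible and pairwise inequivalent. A non-zero closed invariant subspace is therefore the integral over a set of positive measure, and contains all Eisenstein wave packets supported in that set. If it lay in $\mathcal N$, then $W_{t_0}\mathrm{Eis}(\phi_\chi)(1)$ would vanish almost everywhere on that set, for every flat section $\phi$. But this coefficient is a finite product of Jacquet integrals divided by a partial $L(1,\chi)$. On any line $\chi|\cdot|^{i\mathbb R}$ it is, for suitable $\phi$, a non-zero analytic function. This is a contradiction.

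Now suppose that $f\in\mathcal N$. Since $W_tf\neq0$, some cuspidal $\sigma\subset\mathcal N$ is spherical outside $S$ and has $W_t\neq0$. Write $\psi^t=\psi(t\,\cdot)$.

For $v\in S$, the representation $\sigma_v$ is $\psi^{t}$-generic, and hence $\psi^{t_0}$-generic. For $v\notin S$, it is spherical and infinite-dimensional, and $\psi_v^{t_0}$ has conductor $\mathcal O_v$. So it is $\psi^{t_0}$-generic by the Casselman–Shalika formula.

Let $\sigma$ occur in the restriction of a cuspidal representation $\Sigma$ of $\mathrm{GL}_2$. Since $\Sigma$ is globally generic, $W_{t_0}$ is non-zero on some cuspidal constituent $\sigma'$ of its restriction. Uniqueness of Whittaker functionals on $\Sigma_v$ gives $\sigma'_v\cong\sigma_v$ for every $v$. By (Q5), $\sigma'=\sigma$. This contradicts $\sigma\subset\mathcal N$. ∎

**Lemma 6.** For $\Theta$ as in Lemma 4, we have $\Theta_{x_0}\not\equiv0$.

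*Proof.* Let $X=Fe_1+Fe_2$, and let $U$ be the unipotent radical of its stabilizer. It is a Heisenberg group, with centre $\{u(ce_2)\}$ and complementary abelian subgroups $u(Y)$ and $\mathsf E(e_2,Y)$. Identify $\mathrm{SL}(X)\subset H$ with $\mathrm{SL}_2$ by the basis $e_1,-e_2$. Then $u(bf_2)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$.

Let $\omega'$ be the Schrödinger–Weil representation of $(U\rtimes\mathrm{SL}_2)(\mathbb A)$ on $\mathcal S(Y(\mathbb A))$, with central character $\psi$. No metaplectic cover is needed, because $\dim Y$ is even. The element $\mathsf E(e_2,y)$ acts by translation, and evaluation at $0$ is invariant under $u(Y)$ and $u(bf_2)$.

Take $\xi=\xi_S\otimes\bigotimes_{v\notin S}1_{Y(\mathcal O_v)}$. Put $\vartheta_\xi(j)=\sum_{y\in Y(F)}\omega'(j)\xi(y)$, and define the Fourier–Jacobi coefficient
$$f(s)=\int_{[U]}\Theta(ns)\overline{\vartheta_\xi(ns)}\,dn .$$
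This is a continuous function on $[\mathrm{SL}_2]$, spherical outside $S$. Since $(z_{t'},ce_2+y+bf_2)=c+t'b$, unfolding $\vartheta_\xi$ gives
$$W_{t'}f(s)=\int_{Y(\mathbb A)}\Theta_{z_{t'}}(\mathsf E(e_2,y)s)\,\overline{\omega'(s)\xi(y)}\,dy\qquad(t'\in F^\times).\tag{3}$$
At $s=1$ this reduces to an integral over $Y(F_S)$. By Lemma 4 we can choose $\xi_S$ so that $W_tf(1)\neq0$.

We next show that $f$ is bounded, even when $\Theta$ is not cuspidal. Let $\Theta^\psi$ be the $\psi$-coefficient of $\Theta$ along the centre of $U$. The $L^2([U])$-norm of $\vartheta_\xi(\cdot\,s)$ is independent of $s$. It therefore suffices to bound $\Theta^\psi(ns)$ for a single lift, attached to $\Phi$ and $\varphi$.

Use the mixed model $\mathcal S(W^2\times Y^2)$ attached to $X$. In this model $u(ce_2)$ acts by $\psi(c\langle w_1,w_2\rangle)$, and $\mathrm{SL}_2$ acts linearly on $(w_1,w_2)$. The group $U$ acts on each fibre $\mathcal S(Y^2)$ through the Heisenberg group of $W\otimes Y$. Theta functions for $W\otimes Y$ have moderate growth in $g$, uniformly under Heisenberg translations, while $\varphi$ decreases rapidly. So there is a majorant $\Phi^+$ on $W(\mathbb A)^2$, rapidly decreasing at infinity and compactly supported at the finite places, such that
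$$|\Theta^\psi(ns)|\le\int_{[G]}\sum_{\langle w_1,w_2\rangle=1}\Phi^+(g^{-1}(w_1,w_2)s)\,dg
=\mathrm{vol}[G']\int_{G'(\mathbb A)\backslash G(\mathbb A)}\Phi^+(g^{-1}(\varepsilon_1,\varepsilon_1^*)s)\,dg .$$
The last integral converges, because the orbit is a closed quadric whose integral points form one $G(\mathcal O_v)$-orbit. It is independent of $s$, because $s$ acts on $(\varepsilon_1,\varepsilon_1^*)$ through an element of $G(\mathbb A)$ centralizing $G'(\mathbb A)$.

Thus $f\in L^2$, and Lemma 5 gives $W_{t_0}f\neq0$. By (3), $\Theta_{z_{t_0}}\not\equiv0$. Finally, $z_{t_0}$ and $x_0$ are conjugate under $\mathrm O(V_4)(F)$. ∎

## 6. Proof of Theorem A

For $\varphi\in\pi$ and $\xi\in\mathcal S(V_4(\mathbb A))$ put
$$I(\varphi,\xi)=\int_{[J]}\overline{\varphi(j)}\sum_{y\in V_4(F)}\rho_{x_0}(j)\xi(y)\,dj .$$
In the model of §2, the term $w=0$ of the theta kernel does not contribute to $\Theta_{x_0}$. The other $w$ form one $G(F)$-orbit. Hence the lift attached to $\Phi,\varphi$ satisfies
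$$\Theta_{x_0}(h)=\int_{J(\mathbb A)\backslash G(\mathbb A)}I\big(\pi(g)\varphi,\ \omega(g,h)\Phi(\varepsilon_1;x_0,\cdot)\big)\,dg .$$
By Lemma 6, some $I(\varphi,\xi)$ is non-zero.

Let $R_0=\mathrm{SO}(Fe_2+Fy_0+Ff_2)\cong\mathrm{PGL}_2$. It fixes $x_0$, so it commutes with $\rho_{x_0}$. Put $\mathcal I(r)=I(\varphi,r\xi)$. This is a function on $[R_0]$ with $\mathcal I(1)\neq0$. By Poisson summation,
$$\mathcal I(r)=\int_{[J]}\overline{\varphi(j)}\sum_{w\in F^2}\sum_{y\in Y(F)}(\rho_{x_0}(j)r\xi)^\sharp(w;y)\,dj .\tag{4}$$

Suppose that $\ell_T=0$ on $\pi$. We compute the Fourier coefficients of $\mathcal I$ along $U_0=\{\mathsf E(e_2,by_0)\}$, as in the Shimura correspondence [Wa]. The element $\mathsf E(e_2,by_0)$ acts trivially at $w=0$, and by $\psi(\pm b(y,y_0))$ at $w=w_0$. The non-zero $w$ form the orbit $N^+(F)\backslash J(F)$. So each non-trivial coefficient has the form
$$\int_{N^+(F)\backslash J(\mathbb A)}\overline{\varphi(j)}\sum_{y\in Y(F),\ (y,y_0)=c}(\rho_{x_0}(j)r\xi)^\sharp(w_0;y)\,dj\qquad(c\in F^\times).$$
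Integrate first over $[N]$. By (1), the term $y$ produces the factor $\overline{\ell_{Q(x_0,y)}(\pi(j)\varphi)}$. Since $c\neq0$, the pair $x_0,y$ is a basis of $Y$. Thus $Q(x_0,y)$ is rationally equivalent to $T$, and the factor vanishes.

It follows that $\mathcal I$ is left invariant under $U_0(\mathbb A)$. Being $R_0(F)$-invariant, it is also left invariant under the opposite unipotent group. It is therefore left invariant under the identity component of $R_0(F\otimes\mathbb R)$.

For real $\lambda>0$, let $r_\lambda$ act at the archimedean places by $\lambda$ on $e_2$ and by $\lambda^{-1}$ on $f_2$. Then $\mathcal I(r_\lambda)=\mathcal I(1)$. On the other hand,
$$(r_\lambda\xi)^\sharp(w;y)=\lambda^{[F:\mathbb Q]}\xi^\sharp(\lambda w;y).$$
As $\lambda\to\infty$, the sum over $w\ne0$ in (4) is $O(\lambda^{-1})$ times a function of moderate growth in $j$. Since $\varphi$ decreases rapidly on $[J]$, we obtain
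$$\mathcal I(1)=C\lambda^{[F:\mathbb Q]}+o(1)$$
for a constant $C$. This forces $\mathcal I(1)=0$, a contradiction. ∎

## 7. Similitudes and the proof of Theorem B

**Lemma 7.** Let $v$ be finite. Suppose that a smooth representation $\pi_v$ of $G(F_v)$ has a non-zero Whittaker functional for a generic character whose restriction to $N$ is $\psi_{\mathrm{diag}(a,0)}$. Then it has a $\mathrm{diag}(a,b)$-functional for every $b\ne0$.

*Proof.* By the Stone–von Neumann theorem, the $\psi^a$-coinvariants of $\pi_v$ along $\{n(\mathrm{diag}(z,0))\}$ have the form $\omega_a\otimes\varrho$. Here $\omega_a$ is the Schrödinger–Weil representation, and $\varrho$ is a smooth genuine representation of the double cover of $G'(F_v)$. With $N'=N\cap G'$, this gives isomorphisms of twisted Jacquet modules
$$(\pi_v)_{N,\mathrm{diag}(a,b)}\cong\varrho_{N',\psi^b}\qquad(b\in F_v).$$

For $b=0$ the isomorphism is equivariant for the torus of $G'$, up to a fixed genuine character. The left side is then a module for a mirabolic subgroup of the Levi $\mathrm{GL}_2$, and it has non-zero generic part. So it contains the Kirillov module $C_c^\infty(F_v^\times)$. Hence every genuine character of the cover of $\mathcal O_v^\times$ occurs in $\varrho_{N'}$.

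Choose a finitely generated subrepresentation of $\varrho$ whose Jacquet module contains a highly ramified such character. By Frobenius reciprocity it has a non-zero map to a principal series induced from an extension of that character. This principal series is irreducible, and it is $\psi^b$-generic for all $b\neq0$ [Wa]. Exactness of twisted Jacquet functors finishes the proof. ∎

In particular, a generic representation of $\mathrm{GSp}_4(F_v)$ has a $T$-functional for every non-degenerate $T$.

**Proposition 8.** Let $\Pi$ be a tempered cuspidal representation of $\mathrm{GSp}_4(\mathbb A)$. Suppose that $K=F(\sqrt{-\det T})$ is a quadratic extension with $\Pi\not\cong\Pi\otimes\eta_K$. If every $\Pi_v$ has a $T$-functional, then $\ell_T\neq0$ on $\Pi$.

*Proof.* Let $\pi$ be an irreducible constituent of the restriction of the forms in $\Pi$ to $G(\mathbb A)$. Put
$$C_v=\{\nu\in F_v^\times:\pi_v\text{ has a }\nu T\text{-functional}\}.$$
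The restriction of $\Pi_v$ is a finite sum of conjugates of $\pi_v$ by similitudes, so $C_v$ is non-empty. It is stable under norms from $K_v$, since these are similitude factors of $T$. It is also stable under the group $I_v$ of multipliers of those similitudes that preserve the isomorphism class of $\pi_v$. For almost all $v$ we have $1\in C_v$, by the Casselman–Shalika formula and Lemma 7.

Choose $w$ with $\Pi_w\not\cong\Pi_w\otimes\eta_{K,w}$. By Clifford theory, $\Pi_w$ is induced from the subgroup with multipliers in $I_w$. So $\eta_{K,w}$ is non-trivial on $I_w$, and $C_w=F_w^\times$.

We can therefore choose an idele in $\prod C_v$ on which $\eta_K$ is trivial. By class field theory it is an idelic norm times some $\nu\in F^\times$. Then $\nu\in C_v$ for all $v$, and Theorem A gives $\ell_{\nu T}\ne0$ on $\pi$. Translating by a rational similitude gives $\ell_T\neq0$ on $\Pi$. ∎

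*Proof of Theorem B.* Hecke operators relate only coefficients belonging to the same field. So the cusp forms in which $K$ does not occur form a Hecke-stable subspace, and this subspace is spanned by eigenforms. It thus suffices to treat an eigenform $\mathcal F$ outside the Maass space.

Its adelization generates an irreducible representation $\Pi$ [NPS], which is tempered [We]. Each $\Pi_p$ is unramified and tempered, hence generic. Also $\Pi\not\cong\Pi\otimes\eta_K$, since $\eta_K$ ramifies at some prime. Any non-zero coefficient of $\mathcal F$ gives a $T$-functional on $\Pi_\infty$ for one positive definite $T$, and hence for all of them.

Proposition 8 gives $\ell_T\ne0$ on $\Pi$ for positive $T$ with field $K$. Let $P$ be the Siegel parabolic. Then
$$\mathrm{GSp}_4(\mathbb A)=P(\mathbb Q)\,\mathrm{GSp}_4(\mathbb R)^+\,\mathrm{GSp}_4(\hat{\mathbb Z}).$$
So the value of $\ell_T$ on any translate of the adelization is a multiple of some $a(\mathcal F,T')$, with $T'$ rationally similar to $T$. One of these coefficients is therefore non-zero. ∎

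## 8. Ring class towers

*Proof of Theorem C.* Write $K=\mathbb Q(\sqrt{-d})$ with $d>0$ square-free. Put $T=\mathrm{diag}(1,d)$, and take the standard $\psi$. As above, $\ell_T\neq0$ on $\Pi$.

On the holomorphic vector, the Fourier coefficient at any $g_\infty$ is a multiple of its value at the identity. Hence $\Pi$ contains a vector $\varphi$, corresponding to a holomorphic cusp form $\mathcal F$ of weight $k$ and some principal level $M_0$, with $a(\mathcal F,T)\neq0$.

*A lower bound.* The series
$$\sum_{n\in\mathbb Q_{>0}}a(\mathcal F,\mathrm{diag}(1,n))e^{2\pi iM_0n\tau}$$
is a rescaled theta component of the Fourier–Jacobi coefficient of index one. It is therefore a cusp form of weight $k-\frac12$ on some $\Gamma_1(M_1)$. Put $M=2dM_0M_1$. For a prime $p\nmid M$, set
$$a_m=a(\mathcal F,\mathrm{diag}(1,dp^{2m})),\qquad \mathcal R(X)=\sum_{m\ge0}a_mX^m .$$
Decompose the half-integral weight form into eigenforms with nebentypus. By Shimura's recursion [Sh, §1], each eigenform contributes to $\mathcal R$ a term
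$$\frac{c\,(1-\epsilon p^{k-2}X)}{1-\lambda_pX+\epsilon'p^{2k-3}X^2},\qquad|\epsilon|=|\epsilon'|=1 .$$
If its Shimura lift is cuspidal, the poles lie on $|X|=p^{3/2-k}$ by Deligne's bound. The only other case is a unary theta series, with $k=2$ [Ci]. Its contribution has the form $c/(1-\epsilon pX)$.

Thus $\mathcal R$ is a rational function which vanishes at infinity and has all its poles in $|X|\le p^{3/2-k}$. Since $a_0\neq0$, it has a pole. Therefore
$$\limsup_{m\to\infty}|a_m|^{1/m}\ge p^{k-3/2}.\tag{5}$$

*An upper bound.* Embed $K^\times=\mathrm{GSO}(T)$ in $\mathrm{GSp}_4$ by $z\mapsto\mathrm{diag}(z,\det z\cdot{}^tz^{-1})$. The Bessel periods are
$$B_\chi(\varphi')=\int_{\mathbb A^\times K^\times\backslash\mathbb A_K^\times}\ell_T(\Pi(z)\varphi')\chi(z)^{-1}dz .$$
Suppose that $B_\chi\not\equiv0$ for only finitely many ring class characters of conductor dividing $Mp^\infty$.

Let $g_m=\mathrm{diag}(1,p^m,1,p^{-m})$, embedded at all finite places. Left invariance under the rational element $g_m$ gives
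$$\ell_T(\Pi(g_m)\varphi)=e^{-2\pi(1+d)}p^{-km}a_m .\tag{6}$$
Write $\varphi=\varphi_p\otimes\varphi^p$ with $\varphi_p$ spherical. The components of the $g_m$ away from $p$ produce only finitely many translates $\varphi_i^p$ of $\varphi^p$, all of level $M_0$. These are fixed by $K_\infty^\times$, because the weight is scalar and the central character is trivial. They are also fixed by the units away from $p$ of the order of conductor $M$.

By Fourier expansion on the torus, each functional $\ell_i=\ell_T(\,\cdot\otimes\varphi_i^p)$ on $\Pi_p$ is a combination of the finitely many $B_\chi$ above. So $\ell_i$ is invariant under a compact open subgroup $C$ of $(\mathrm{SO}(T)N)(\mathbb Q_p)$.

Let $P'\subset G$ be the stabilizer of the line through $\varepsilon_2^*$. The orbit of this line under $\mathrm{SO}(T)N$ is open in $\mathbb P(W)$: the group $N$ supplies two tangent directions and $\mathrm{SO}(T)$ the third. Hence $C\,P'(\mathbb Z_p)$ contains a compact open subgroup $C'$ of $G(\mathbb Q_p)$. Moreover $g_m^{-1}P'(\mathbb Z_p)g_m\subset G(\mathbb Z_p)$ for $m\ge0$. It follows that
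$$\ell_i(\Pi_p(g_m)\varphi_p)=\frac1{\mathrm{vol}\,C'}\int_{C'}\ell_i(\Pi_p(cg_m)\varphi_p)\,dc .$$
The right side is a fixed smooth matrix coefficient of $\Pi_p$, evaluated at $g_m$. By temperedness and Harish-Chandra's estimate it is $O_\epsilon(p^{(-2+\epsilon)m})$. Then (6) gives
$$a_m=O_\epsilon(p^{(k-2+\epsilon)m}),$$
which contradicts (5).

So infinitely many of these $B_\chi$ are non-zero. For tempered $\Pi$, Furusawa and Morimoto proved that $B_\chi\not\equiv0$ implies $L(\frac12,\Pi\times\mathrm{AI}(\chi))\ne0$ [FM, Theorem 1.1(1) and Corollary 1.1]. ∎

*Proof of Corollary D.* In both cases there is an associated cuspidal representation $\Sigma$ of $\mathrm{GL}_4(\mathbb A_{\mathbb Q})$ of symplectic type, by hypothesis in (1) and by [KS] in (2). It is tempered, by the weight–monodromy theorem for abelian varieties.

The associated Galois representation remains absolutely irreducible over every number field, by Faltings in (1) and by Serre's open image theorem in (2). Hence $\Sigma\not\cong\Sigma\otimes\eta_K$.

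By Arthur's multiplicity formula for $\mathrm{SO}_5=\mathrm{PGSp}_4$ [Ar, Theorem 1.5.2], every member of the global packet of $\Sigma$ occurs in the discrete spectrum. Being tempered, it is cuspidal. Choose the member which is generic at all finite places and holomorphic at infinity. Its scalar weight is $2$ in (1) and $3$ in (2). Now apply Theorem C. ∎

## References

- [Ar] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61 (2013).
- [BCGP] G. Boxer, F. Calegari, T. Gee, V. Pilloni, *Modularity theorems for abelian surfaces*, arXiv:2502.20645.
- [CFK] Y. Cai, S. Friedberg, E. Kaplan, *Doubling constructions: global functoriality for symplectic and general spin groups*, Invent. Math. 238 (2024).
- [Ci] B. Cipra, *On the Niwa–Shintani theta-kernel lifting of modular forms*, Nagoya Math. J. 91 (1983).
- [CV] C. Cornut, V. Vatsal, *Nontriviality of Rankin–Selberg L-functions and CM points*, in *L-functions and Galois representations* (2007).
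- [DS] S. Das, A. Sarkar, *Statistics of fundamental Fourier coefficients of cusp forms*, arXiv:2611.30687.
- [FM] M. Furusawa, K. Morimoto, *On the Gross–Prasad conjecture with its refinement for (SO(5), SO(2)) and the generalized Böcherer conjecture*, Compos. Math. 160 (2024); numbering as in arXiv:2205.09503.
- [GQT] W. T. Gan, Y. Qiu, S. Takeda, *The regularized Siegel–Weil formula (the second term identity) and the Rallis inner product formula*, Invent. Math. 198 (2014).
- [GT] W. T. Gan, S. Takeda, *A proof of the Howe duality conjecture*, J. Amer. Math. Soc. 29 (2016).
- [HLS] M. Harris, J.-S. Li, B. Sun, *Theta correspondences for close unitary groups*, in *Arithmetic geometry and automorphic forms* (2011).
- [HN] M.-L. Hsieh, K. Namikawa, *Bessel periods and the non-vanishing of Yoshida lifts modulo a prime*, Math. Z. 285 (2017).
- [Ho] R. Howe, *Transcending classical invariant theory*, J. Amer. Math. Soc. 2 (1989).
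- [HY] M.-L. Hsieh, S. Yamana, *Bessel periods and anticyclotomic p-adic spinor L-functions*, arXiv:1810.03231.
- [JLS] J. Jääsaari, S. Lester, A. Saha, *On fundamental Fourier coefficients of Siegel cusp forms of degree 2*, J. Inst. Math. Jussieu 22 (2023).
- [JS] H. Jacquet, J. Shalika, *A non-vanishing theorem for zeta functions of GL(n)*, Invent. Math. 38 (1976).
- [JZ] D. Jiang, L. Zhang, *On the non-vanishing of the central value of certain L-functions: unitary groups*, J. Eur. Math. Soc. 22 (2020).
- [KS] H. Kim, F. Shahidi, *Functorial products for GL(2)×GL(3) and the symmetric cube for GL(2)*, Ann. of Math. 155 (2002).
- [Li] J.-S. Li, *Nonexistence of singular cusp forms*, Compositio Math. 83 (1992).
- [LL] J.-P. Labesse, R. Langlands, *L-indistinguishability for SL(2)*, Canad. J. Math. 31 (1979).
- [Ma] J. Marzec, *Non-vanishing of fundamental Fourier coefficients of paramodular forms*, J. Number Theory 182 (2018).
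- [MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291 (1987).
- [NPS] H. Narita, A. Pitale, R. Schmidt, *Irreducibility criteria for local and global representations*, Proc. Amer. Math. Soc. 141 (2013).
- [R] D. Ramakrishnan, *Modularity of the Rankin–Selberg L-series, and multiplicity one for SL(2)*, Ann. of Math. 152 (2000).
- [Ra] S. Rallis, *On the Howe duality conjecture*, Compositio Math. 51 (1984).
- [RY] M. Radziwiłł, L. Yang, *Non-vanishing of twists of $\mathrm{GL}_4(\mathbb A_{\mathbb Q})$ L-functions*, arXiv:2304.09171.
- [Sa] A. Saha, *Siegel cusp forms of degree 2 are determined by their fundamental Fourier coefficients*, Math. Ann. 355 (2013).
- [Sh] G. Shimura, *On modular forms of half integral weight*, Ann. of Math. 97 (1973).
- [SS] A. Saha, R. Schmidt, *Yoshida lifts and simultaneous non-vanishing of dihedral twists of modular L-functions*, J. London Math. Soc. 88 (2013).
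- [Wa] J.-L. Waldspurger, *Correspondance de Shimura*, J. Math. Pures Appl. 59 (1980).
- [We] R. Weissauer, *Endoscopy for GSp(4) and the cohomology of Siegel modular threefolds*, Lecture Notes in Math. 1968 (2009).
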